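\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\ddiv{\operatorname{div}}
\def\ub{\mathbf{u}}
\def\vb{\mathbf{v}}
\def\Ub{\mathbf{U}}
\def\tA{\tilde A}
\def\tn{\tilde\nabla}
\def\sA{\mathsf A}
\def\sD{\mathsf D}
\def\sK{\mathsf K}
\def\sM{\mathsf M}
\def\sV{\mathsf V}

\begin{document}

\title{The sharp threshold for uniqueness of weak solutions to the three-dimensional Cahn-Hilliard-Darcy system with mass source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cahn-Hilliard-Darcy system with the quartic potential in an arbitrary smooth bounded domain of $\mathbb R^3$. The mass source $S$ is any given square integrable function with zero mean, and $S=0$ is allowed. We first prove that every initial datum in $W^{1,3}$, in particular in $H^{3/2}$, has a local solution that is unique among all weak solutions satisfying the energy inequality. We then prove that both exponents are optimal. For every $1\le s<3/2$, a dense set of data in $H^s$ gives rise to a continuum of weak solutions, all of which satisfy the energy identity and are strong at positive times. In particular, weak solutions are not unique in three dimensions.\medskip

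\noindent\textbf{Keywords}: Cahn-Hilliard-Darcy system; weak solutions; non-uniqueness; critical spaces.\\
\textbf{AMS Subject Classification}: 35A02, 35K35, 35Q35, 76D27
\end{abstract}

\section{Introduction}

Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth boundary. We are concerned with the Cahn-Hilliard-Darcy (CHD) system
\begin{align}
&\phi_t+\ddiv(\ub\phi)=\Delta\mu+S,\qquad \mu=-\Delta\phi+f'(\phi),\qquad f(\phi)=\tfrac14\phi^4-\tfrac12\phi^2,\label{1}\\
&\ub=-\nabla p+\mu\nabla\phi,\qquad \ddiv\ub=S,\label{2}
\end{align}
in $(0,T)\times\Omega$, together with the conditions
\begin{equation}\label{3}
\partial_\nu\phi=\partial_\nu\mu=\ub\cdot\nu=0\ \text{ on }\partial\Omega,\qquad \phi|_{t=0}=\phi_0 .
\end{equation}
This is a basic diffuse interface model of tumor growth \cite{Wise}. The unknowns are the tumor fraction $\phi$, the chemical potential $\mu$, the velocity $\ub$ and the pressure $p$, while $S$ is a prescribed proliferation rate. For $S=0$ one obtains the Cahn-Hilliard-Hele-Shaw system for two-phase flow. The physical constants have been set equal to one.

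Let us review what is known. For $S=0$, strong solutions exist globally in 2D and locally in 3D, by Wang and Zhang \cite{WZ} on the torus and by Lowengrub, Titi and Zhao \cite{LTZ} in a box. Jiang, Wu and Zheng \cite{JWZ} treated a non-zero source. In 3D, their Theorem 2.1 gives at least one global weak solution for $\phi_0\in H^1$ and $S\in L^2_tL^2_x$. It gives a unique local strong solution if moreover $\phi_0\in H^2$, $\partial_\nu\phi_0=0$ and $S\in L^\infty_tH^{-1}_x$. Later work covers the logarithmic potential, unmatched viscosities and sources depending on $\phi$ \cite{GGW,G,GLRS}. In particular, Giorgini \cite{G} proved that weak solutions with the polynomial potential are unique in 2D. In 3D, uniqueness is known when one or both solutions are more regular: see \cite{FW}, and \cite{HWW} for a related system. It also holds for the nonlocal variant of the model \cite{DGG}. To our knowledge, the uniqueness of weak solutions to \eqref{1}--\eqref{3} has remained open, even for $S=0$.

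We answer this question in the negative, and we find the exact Sobolev regularity of the datum at which uniqueness is lost. The leading terms of the system are invariant under $\phi\mapsto\phi(\lambda^4t,\lambda x)$, for which $H^{3/2}$ and $W^{1,3}$ are critical. Theorem \ref{T1} extends the local theory of \cite{JWZ} to $\phi_0\in W^{1,3}$ and $S\in L^2_tL^2_x$, with uniqueness among all weak solutions that satisfy the energy inequality. Theorem \ref{T2}, our main result, shows that uniqueness fails for a dense set of data as soon as the regularity is lower. The source is given in advance and plays no role in the construction.

The idea of deriving non-uniqueness from instability goes back, for the Navier-Stokes equations, to Jia and \v Sver\'ak \cite{JS}; see also \cite{ABC,HWY}. Our datum is a sum of oscillations at separated frequencies, through which a difference of solutions travels from infinitely small scales to a fixed scale. Cascades of this kind were used by Palasek \cite{P} and by Coiculescu and Palasek \cite{CP}. The closest works are those of Hou, Qin, Song and Zhang \cite{HQSZ} on the Navier-Stokes equations and of Li, Liu, Titi and Wang \cite{LLTW} on the primitive equations. Like them, we prescribe an observation at a positive time and let the initial perturbation vanish in the limit.

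The present proof has three particular features. First, an eigenfunction of the Laplacian generates no flow, but a suitable cellular one is violently unstable at large amplitude. This is an analogue of the coalescence instability of magnetic islands \cite{FK}. We show that the growing mode leaves behind a dipole of definite sign. Second, we never need to identify the fastest mode or bound its growth. The linearization has a gradient structure with a mobility that is monotone in time, and this gives a right inverse at each growth rate we need (Lemma \ref{RI}). Third, we place unstable packets on a fine net in $\Omega$, so that every sufficiently smooth solution of the adjoint equation is amplified by one of them. A duality argument, as in control theory \cite{L}, then produces the solutions. This is why the result holds in every smooth domain and near every strong solution.

Section 2 contains the notation and the statements. In Section 3 we study the linearized equation and prove Theorem \ref{T1}. Section 4 deals with packets of a single frequency, and Section 5 iterates over the frequencies to prove Theorem \ref{T2}. The right inverse is constructed in the Appendix.

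\section{Preliminaries and Main Results}

The norm of $L^2(\Omega)$ is $\|\cdot\|$, that of $L^p(\Omega)$ is $\|\cdot\|_p$, and $(\cdot,\cdot)$ denotes the $L^2$ product and the dualities extending it. Let $A=-\Delta$ with the Neumann condition. For $s\ge0$, let $V^s$ be the domain of $(1+A)^{s/2}$ and let $V^{-s}$ be its dual. Then $V^s\subset H^s$, with equality for $s<3/2$, and $V^2=\{\phi\in H^2:\partial_\nu\phi=0\}$. A dot, as in $\dot V^s$, indicates zero mean. The Helmholtz-Leray projection $P$ is bounded on $L^p$ and on $W^{1,p}$ for $1<p<\infty$ \cite{GM}. We write $L^qV^s$ for $L^q(I;V^s)$ when the interval $I$ is clear, and we set
\[
X(I)=L^2(I;V^4)\cap H^1(I;L^2),\qquad \|\phi\|_{X(I)}=\sup_I\|\phi\|_{V^2}+\|\phi\|_{L^2V^4}+\|\phi_t\|_{L^2L^2}.
\]
Throughout, $S\in L^2(0,T;\dot L^2)$ is fixed. The constants $C,c>0$ depend only on $\Omega$, $T$ and $\|S\|_{L^2(0,T;L^2)}$. The energy is $E(\phi)=\int_\Omega(\frac12|\nabla\phi|^2+f(\phi))\,dx$. Weak and strong solutions are those of \cite{JWZ}.

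\begin{definition}
(i) A \emph{weak solution} on $[0,T]$ is a triplet with
\[
\phi\in C_w([0,T];V^1)\cap L^2V^3,\quad \phi_t\in L^{8/5}V^{-1},\quad \ub\in L^2L^2,\quad p\in L^{8/5}\dot V^1,
\]
such that $\phi(0)=\phi_0$, $\ub=-\nabla p+\mu\nabla\phi$ and, for a.e.\ $t$ and all $\xi\in V^1$,
\[
(\phi_t,\xi)+(\nabla\mu-\phi\ub,\nabla\xi)=(S,\xi)=-(\ub,\nabla\xi).
\]
(ii) It is an \emph{energy solution} if, for a.e.\ $t$,
\begin{equation}\label{EI}
E(\phi(t))+\int_0^t\big(\|\nabla\mu\|^2+\|\ub\|^2\big)\le E(\phi_0)+\int_0^t\big(S,(1-\phi)\mu+p\big).
\end{equation}
Equality for all $t$ is called the \emph{energy identity}.

\noindent(iii) It is \emph{strong} on an interval $I$ if $\phi\in X(I)$.
\end{definition}

The velocity and the pressure are determined by $\phi$. Indeed, $P(f'(\phi)\nabla\phi)=0$, so that
\[
\ub=\ub_\phi+\vb,\qquad \ub_\phi=P(A\phi\nabla\phi),\qquad \vb=-\nabla A^{-1}S,\qquad \|\vb\|_{H^1}\le C\|S\|.
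\]
The system thus reduces to
\begin{equation}\label{N}
\mathcal N(\phi):=\phi_t+A^2\phi+B(\phi,\phi,\phi)+G(\phi)=S,
\end{equation}
where $B(\phi_1,\phi_2,\phi_3)=\nabla\phi_1\cdot P(A\phi_2\nabla\phi_3)$ and $G(\phi)=Af'(\phi)+\ddiv(\vb\phi)$. Our results are as follows.

\begin{theorem}\label{T1}
For every $\phi_0\in W^{1,3}(\Omega)$ there are $T_*\in(0,T]$ and a weak solution on $[0,T_*]$ that satisfies the energy identity and is strong on $[t,T_*]$ for all $t>0$. Every energy solution with datum $\phi_0$ coincides with it on $[0,T_*]$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\Phi_0$ be a strong solution on $[0,T]$, and let $1\le s_0<3/2$ and $\varepsilon>0$. There exist a datum
\[
\phi_0\in\bigcap_{s<3/2}H^s(\Omega),\qquad \|\phi_0-\Phi_0(0)\|_{H^{s_0}}<\varepsilon,
\]
numbers $\vartheta_0,t_1>0$, and weak solutions $\phi^\vartheta$ on $[0,T]$, $0\le\vartheta\le\vartheta_0$, all with datum $\phi_0$ and source $S$, such that:
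\begin{itemize}
\item[(i)] each $\phi^\vartheta$ belongs to $C([0,T];H^s)\cap L^2(0,T;H^{s+2})$ for all $s<3/2$, satisfies the energy identity, and is strong on $[t,T]$ for all $t>0$;
\item[(ii)] $\phi^\vartheta(t)\ne\phi^{\vartheta'}(t)$ whenever $\vartheta\neq\vartheta'$ and $0<t\le t_1$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{C}
Let $s\ge1$ and $q\ge2$. Energy solutions are unique for a short time for every datum in $H^s(\Omega)$ if and only if $s\ge3/2$, and for every datum in $W^{1,q}(\Omega)$ if and only if $q\ge3$. Below these thresholds, the data with a continuum of energy solutions on every short time interval are dense.
\end{corollary}

\begin{remark}
For $S=0$ and $\Phi_0=0$, uniqueness fails for arbitrarily small data in $H^{s_0}$. We do not decide whether strong solutions in 3D can blow up. Our packets have unbounded amplitudes, so the proof does not cover bounded data, the logarithmic potential, or the endpoint $\nabla\phi_0\in L^{3,\infty}$.
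\end{remark}

\section{Well-posedness}

\subsection{Strong solutions and the linearized equation}

Let $Q(\phi_1,\phi_2)\psi$ be half the sum of $B$ over the six permutations of $(\phi_1,\phi_2,\psi)$. The derivative of $\mathcal N$ at $\phi$ is
\[
L_\phi=\partial_t+A^2+\mathcal B_\phi,\qquad \mathcal B_\phi\psi=Q(\phi,\phi)\psi+G'(\phi)\psi,\qquad G'(\phi)\psi=A(f''(\phi)\psi)+\ddiv(\vb\psi).
\]
All values of $B$, $G$ and $G'$ have zero mean. We shall use $V^{11/4}\subset W^{2,4}\subset C^{1,1/4}(\overline\Omega)$.

\begin{lemma}
For functions in $V^4$ and $\zeta\in V^{11/4}$,
\begin{align}
\|B(\phi_1,\phi_2,\phi_3)\|&\le C\|\nabla\phi_1\|_6\|A\phi_2\|_6\|\nabla\phi_3\|_6,\label{B}\\
\|G'(\phi)\psi\|&\le C(1+\|\phi\|_{V^2}^2)\|\psi\|_{V^2}+C\|S\|\|\psi\|_{V^{7/4}},\label{G}\\
|(Q(\phi_1,\phi_2)\psi,\zeta)|&\le C\|\phi_1\|_{W^{1,4}}\|\phi_2\|_{W^{1,4}}\|\psi\|_{V^1}\|\zeta\|_{V^{11/4}},\label{Qw}\\
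|(G'(\phi)\psi,\zeta)|&\le C\big((1+\|\phi\|_{W^{1,4}}^2)\|\psi\|+\|S\|\|\psi\|_{V^{-1}}\big)\|\zeta\|_{V^{11/4}}.\label{Gw}
\end{align}
\end{lemma}
\begin{proof}
The first estimate is H\"older's inequality. The second holds because $H^2$ is an algebra and $\|\ddiv(\vb\psi)\|\le\|S\|\|\psi\|_\infty+\|\vb\|_6\|\nabla\psi\|_3$. Next, the field $\Ub=P(\phi_1\nabla\zeta)$ satisfies $\|\nabla\Ub\|_p\le C\|\phi_1\|_{W^{1,p}}\|\zeta\|_{W^{2,4}}$ for $p=2,4$. Integration by parts gives
\[
\big(B(\phi_1,\phi_2,\phi_3)+B(\phi_1,\phi_3,\phi_2),\zeta\big)=-\int_\Omega(\nabla\phi_2\otimes\nabla\phi_3+\nabla\phi_3\otimes\nabla\phi_2):\nabla\Ub\,dx,
\]
and \eqref{Qw} follows. Finally, $(G'(\phi)\psi,\zeta)=(f''(\phi)\psi,A\zeta)-(\psi,\vb\cdot\nabla\zeta)$ and $\|\vb\cdot\nabla\zeta\|_{H^1}\le C\|S\|\|\zeta\|_{W^{2,4}}$.
\end{proof}

\begin{lemma}\label{lin}
Every datum in $V^2$ has a unique local strong solution, which can be continued as long as it stays bounded in $V^2$. Moreover, let $I=[t',t'']\subset[0,T]$, $\Lambda\ge1$ and $\|\phi\|_{X(I)}\le\Lambda$.

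(i) If $\phi$ is a strong solution, the solution map $V^2\to X(I)$ is defined and $C^1$ on the ball of radius $e^{-C\Lambda^8}$ about $\phi(t')$, with Lipschitz constant $e^{C\Lambda^8}$. Its derivative at $\phi(t')$ is given by $L_\phi\psi=0$.

(ii) The equation $L_\phi\psi=0$ has a unique solution for each $\psi(t')\in V^2$, and
\begin{equation}\label{fw}
\|\psi\|_{X(I)}\le C\|\psi(t')\|_{V^2}+C\Lambda^{60}\|\psi\|_{L^2V^{-1}}.
\end{equation}

(iii) For $z(t'')\in\dot V^{11/4}$ and $g\in L^2\dot V^1$, the adjoint equation $L_\phi^*z=g$, posed on functions of zero mean, has a unique solution $z\in C(I;\dot V^{11/4})$. It satisfies
\begin{align}
&(\psi(t''),z(t''))-(\psi(t'),z(t'))=\int_I\big((L_\phi\psi,z)-(\psi,g)\big)\quad\text{for }\psi\in X(I)\text{ of zero mean},\label{dual}\\
&\sup_I\|z\|_{V^{11/4}}\le C\|z(t'')\|_{V^{11/4}}+C\|g\|_{L^2V^1}+C\Lambda^{60}\|z\|_{L^2L^2}.\label{bw}
\end{align}
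\end{lemma}
\begin{proof}
Maximal regularity gives $\|\psi\|_{X(I)}\le C(\|\psi(t')\|_{V^2}+\|\psi_t+A^2\psi\|_{L^2L^2})$. By \eqref{B}, \eqref{G} and $X\subset L^4V^3$,
\begin{equation}\label{pert}
\|\mathcal B_\phi\psi\|_{L^2L^2}\le C\Lambda^2\big(\|\psi\|_{L^2V^3}+\|\psi\|_{L^4V^2}\big)+C\|S\|_{L^2(I;L^2)}\|\psi\|_{L^\infty V^{7/4}}.
\end{equation}
The right side is at most $C(\Lambda^2|I|^{1/4}+\|S\|_{L^2(I;L^2)})\|\psi\|_{X(I)}$. We split $I$ into at most $C\Lambda^8$ intervals on which this factor is small. The contraction principle and the inverse function theorem on each of them give the first assertion, (i), and the solvability in (ii).

For \eqref{fw}, use interpolation and the inequality
\[
\|\psi\|_{L^\infty V^{7/4}}^2\le\|\psi(t')\|_{V^2}^2+2\|\psi\|_{L^2V^{7/2}}\|\psi_t\|_{L^2L^2}.
\]
They bound \eqref{pert} by $C\|\psi(t')\|_{V^2}+C\Lambda^2\|\psi\|_{L^2V^{-1}}^{1/20}\|\psi\|_X^{19/20}$, and Young's inequality concludes.

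By \eqref{Qw} and \eqref{Gw}, $\mathcal B_\phi^*z=F_1+F_2$ with $\|F_1\|_{V^{-1}}\le C\Lambda^2\|z\|_{V^{11/4}}$ and $\|F_2\|_{V^1}\le C\|S\|\|z\|_{V^{11/4}}$. The norms of $e^{-tA^2}$ from $V^{-1}$ and from $V^1$ into $V^{11/4}$ are at most $Ct^{-15/16}$ and $Ct^{-7/16}$. Hence, for $\Gamma\ge1$, the Duhamel integral of $\mathcal B^*_\phi z$ against $e^{-t(A^2+\Gamma)}$ is an operator of norm at most $C\Lambda^2\Gamma^{-1/16}$ on $C(I;\dot V^{11/4})$. Choose $\Gamma=C\Lambda^{32}$ so that this norm is at most $1/2$. We obtain a unique $e^{-\Gamma(t''-t)}z$ by contraction, and \eqref{dual} follows by differentiating $(\psi,z)$. Adding $\Gamma z$ to both sides of the equation gives
\[
\sup_I\|z\|_{V^{11/4}}\le C\|z(t'')\|_{V^{11/4}}+C\|g+\Gamma z\|_{L^2V^1}.
\]
Since $\|z\|_{V^1}\le\|z\|^{7/11}\|z\|_{V^{11/4}}^{4/11}$, Young's inequality yields \eqref{bw}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

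\emph{Existence.} Let $\mathcal Y=L^4(0,T_*;W^{2,3})\cap L^8(0,T_*;W^{1,6})$ and $\phi_L=e^{-tA^2}\phi_0\in C([0,T];V^1)\cap L^2V^3$. We use two known facts. The Neumann Laplacian on $L^3$, with domain $W^{2,3}_N$, is sectorial of angle zero \cite[Chapter 7]{O}. Also $(L^3,W^{2,3}_N)_{1/2,4}=B^1_{3,4}\supset W^{1,3}$ \cite[Theorem 4.3.3]{Tr}.

By the first fact, $\|\phi_L(t)\|_{W^{2,3}}\le Ct^{-1/2}K(t^{1/2},\phi_0)$, where $K$ is the $K$-functional of this couple. By the second, $\phi_L\in L^4W^{2,3}\cap L^\infty B^1_{3,4}$. As $\|\xi\|_{W^{1,6}}^2\le C\|\xi\|_{B^1_{3,4}}\|\xi\|_{W^{2,3}}$, we get $\phi_L\in\mathcal Y$, and $\|\phi_L\|_{\mathcal Y}\to0$ as $T_*\to0$. H\"older's inequality gives
\[
\|B(\phi,\phi,\phi)+G(\phi)\|_{L^2L^{3/2}}\le C\|\phi\|_{\mathcal Y}^3+CT_*^{1/4}\|\phi\|_{\mathcal Y}+C\|S\|_{L^2(0,T_*;L^2)}\|\phi\|_{L^\infty V^1},
\]
and the corresponding estimate for differences. Moreover $L^{3/2}\subset V^{-1/2}$, and the Duhamel operator maps $L^2V^{-1/2}$ into $C([0,T_*];V^{3/2})\cap L^2V^{7/2}\subset\mathcal Y$. For small $T_*$, a contraction in a small ball of this space gives a solution $\bar\phi=\phi_L+\varphi$ of \eqref{N}. It lies in $L^2V^3\cap H^1V^{-1}$, so we may test with $\mu$, and the energy identity holds. Also $\ub_{\bar\phi}\in L^{8/3}L^2$, and $\bar\phi\in L^{8/3}(t,T_*;V^3)$ for $t>0$.

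\emph{Uniqueness.} We use the relative energy method. Let $\phi$ be an energy solution with the same datum. Since $\phi\in L^8L^\infty$, we have $f'(\phi)\in L^4V^1$, and so $\frac{d}{dt}\int f(\phi)=(\phi_t,f'(\phi))$. We subtract this from \eqref{EI} and use $\|\ub\|^2=\|\ub_\phi\|^2+\|\vb\|^2$ and $(S,p)=\|\vb\|^2-(\vb,\mu\nabla\phi)$. The result is
\[
\tfrac12\|\nabla\phi(t)\|^2+\int_0^t\big(\|\nabla A\phi\|^2+\|\ub_\phi\|^2\big)\le\tfrac12\|\nabla\phi_0\|^2+\int_0^t(S-G(\phi),A\phi).
\]
The same holds for $\bar\phi$ with equality. For $t>0$ the regularity above justifies
\[
\frac{d}{dt}(\nabla\phi,\nabla\bar\phi)=(\phi_t,A\bar\phi)+(\bar\phi_t,A\phi).
\]
After inserting the equations, all terms are integrable up to $t=0$, because $\phi\in L^4V^2\cap L^{8/3}V^{5/2}$ and $\bar\phi\in\mathcal Y$. Combining the three relations, we find for $\psi=\phi-\bar\phi$ and $\mathbf d=\ub_\phi-\ub_{\bar\phi}$ that
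\[
\tfrac12\|\nabla\psi(t)\|^2+\int_0^t\big(\|\nabla A\psi\|^2+\|\mathbf d\|^2\big)\le\int_0^t\Big((\mathbf d,A\bar\phi\nabla\psi)-(\ub_{\bar\phi},A\psi\nabla\psi)-(G(\phi)-G(\bar\phi),A\psi)\Big).
\]
The function $\psi$ has zero mean. The three terms on the right are bounded by constants times
\begin{gather*}
\|\mathbf d\|\|A\bar\phi\|_3\|\nabla\psi\|^{1/2}\|\nabla A\psi\|^{1/2},\qquad \|\ub_{\bar\phi}\|\|\nabla\psi\|^{3/4}\|\nabla A\psi\|^{5/4},\\
(1+\|\phi\|_{V^2}^2+\|\bar\phi\|_{V^2}^2+\|S\|)\|\nabla\psi\|\|\nabla A\psi\|.
\end{gather*}
The functions $\|A\bar\phi\|_3^4$, $\|\ub_{\bar\phi}\|^{8/3}$, $\|\phi\|_{V^2}^4$, $\|\bar\phi\|_{V^2}^4$ and $\|S\|^2$ are integrable in time. Hence $\psi=0$ by the inequalities of Young and Gronwall.

\emph{Regularity.} For a.e.\ $t>0$ we have $\bar\phi(t)\in V^2$. The strong solution issuing from it equals $\bar\phi$, by the preceding argument. By \eqref{B} and $\|A\bar\phi\|_6^2\le C\|\bar\phi\|_{V^2}\|\bar\phi\|_{V^4}$, it satisfies
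\[
\frac{d}{dt}\|\bar\phi\|_{V^2}^2\le C(1+\|\bar\phi\|_{W^{1,6}}^8+\|S\|^2)(1+\|\bar\phi\|_{V^2}^2).
\]
It therefore continues up to $T_*$.\qed

\section{Unstable Wave Packets}

In this section $M$ is a sufficiently large parameter, $\ell=\log M$, and
\[
\rho=\exp(\ell^{1.01}),\quad R=\exp(\ell^{1.02}),\quad \lambda=\exp(\ell^{1.03}),\quad r=\rho^{9/10},\quad t_*=M\lambda^{-4}.
\]
We use the variables $y=\lambda x$ and $\tau=\lambda^4t\in[0,M]$, and the functions
\[
a(\tau)=Me^{-\tau},\qquad \varpi(\tau)=\exp\big(\sqrt\ell\,(\ell-\tau)_+\big).
\]
Each of the numbers $M,\rho,R,\lambda,\varpi(1)$ exceeds any fixed power of the preceding one when $M$ is large. This will be used constantly.

For a nonnegative self-adjoint operator $\sA$ on a Hilbert space, $Y$ denotes the $L^2$ space in $\tau$ with values in that space, and
\begin{equation}\label{Z}
\|\psi\|_Z=\sup_\tau\|(1+\sA)\psi\|+\|(1+\sA)^2\psi\|_Y+\|\psi_\tau\|_Y .
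\end{equation}

\subsection{A periodic problem}

Let $\beta=1/3$, $\alpha=\sqrt8/3$ and $w=\sin(\alpha y_1)\cos(\beta y_2)$, so that $-\Delta w=w$. Let $\mathbb T$ be the two-dimensional torus with periods $2\pi/\alpha$ and $2\pi/\beta$. In this subsection, norms and the projection $P$ refer to $\mathbb T$, and $\sA=-\Delta$.

\begin{lemma}\label{cell}
On $(0,M)\times\mathbb T$ there is a solution $\Psi$, odd in $y_2$, of
\begin{equation}\label{cellq}
\Psi_\tau+\Delta^2\Psi+a^2\nabla w\cdot\Ub=0,\qquad \Ub=P\big((-\Delta-1)\Psi\,\nabla w\big),
\end{equation}
such that $\|\varpi\Psi\|_Z\le M^C$, the field $\Ub$ has zero mean, and
\begin{equation}\label{dip}
\int_{\mathbb T}w\Ub\,dy=\delta(\tau)\mathbf e_2,\qquad \delta>0,\qquad \int_1^Ma^2\delta\,d\tau\ge c/M .
\end{equation}
\end{lemma}
\begin{proof}
Consider the functions that are even in $y_1$, odd in $y_2$, and have periods $\pi/\alpha$ and $\pi/\beta$. Each of these four symmetries maps $w$ to $\pm w$. Hence \eqref{cellq} preserves this class, and $\Ub$ has zero mean, since it changes sign under the two translations. The class is spanned by $\cos(2j\alpha y_1)\sin(2l\beta y_2)$ with $j\ge0$, $l\ge1$. On it, $\sD=-\Delta-1$ has the simple eigenvalue $-5/9$, with eigenfunction $b=\sin(2\beta y_2)$, and all other eigenvalues are at least $7/9$.

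The field $w\mathbf e_i+\nabla\partial_iw$ is divergence free. Its scalar product with $\nabla w$ equals $\frac12\partial_i(w^2+|\nabla w|^2)$, and
\[
w^2+|\nabla w|^2=\tfrac12\big(1-\beta^2\cos2\alpha y_1+\alpha^2\cos2\beta y_2\big).
\]
Pairing this field with $\Ub$, we obtain $(w,U_1)=0$ and
\begin{equation}\label{del}
\delta=(w,U_2)=-\tfrac12\alpha^2\beta\,(\sD\Psi,b)=\tfrac5{18}\alpha^2\beta\,(\Psi,b).
\end{equation}
In particular, $\|\Ub\|\ge c|(\Psi,b)|$.

Let $\Psi(0)$ be a positive multiple of $b$, and put $\Theta=e^\tau\Psi$ and $N=-(\sD\Theta,\Theta)$. Since $\Delta^2-1=(1-\Delta)\sD$,
\[
N'=2\|\sD\Theta\|_{H^1}^2+2a^2e^{2\tau}\|\Ub\|^2.
\]
So $N$ is positive and increasing. As $N\le C(\Theta,b)^2$, the coefficient $(\Theta,b)$ stays positive, and $N'\ge ca^2N$. Normalize $\Psi$ by $N(\ell)=1$. Then $(\Psi,b)\ge c/M$ on $[\ell,\ell+1]$, and \eqref{dip} follows from \eqref{del}.

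For $\tau\le\ell$ we have $N\le e^{-c(a^2-1)}$ and $\varpi=a^{\sqrt\ell}$. Hence $\varpi^2N\le(C\sqrt\ell)^{\sqrt\ell}\le M$ there. Integrating by parts,
\[
\int_0^\ell\varpi^2\|\Psi\|_{H^2}^2\,d\tau\le C\int_0^\ell\varpi^2N'\,d\tau\le M^2,\qquad \varpi(0)^2\|\Psi(0)\|_{H^2}^2\le CM .
\]
Now apply \eqref{MR} to $\varpi\Psi$ on $(0,\ell)$, and \eqref{late} on $(\ell,M)$.
\end{proof}

\subsection{Localization}

A direct cut-off of $w$ would leave an error that is large in $L^2$. We therefore first replace $w$ by a decaying eigenfunction on $\mathbb R^3$. Fix $\chi\in C_c^\infty(\mathbb R^2)$ with integral one and vanishing moments of orders $1,\dots,9$, and set
\[
w_\rho(y)=\int_{\mathbb R^2}\sin\big(\sqrt{1-|\eta|^2}\,y_1\big)\cos(\eta_1y_2+\eta_2y_3)\,\rho^2\chi\big(\rho(\eta_1-\beta),\rho\eta_2\big)\,d\eta .
\]
Then $-\Delta w_\rho=w_\rho$, and $w_\rho$ is odd in $y_1$. For $m\le7$,
\begin{equation}\label{wr}
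\begin{gathered}
\|\nabla^mw_\rho\|_{L^\infty(\mathbb R^3)}\le C,\qquad \|\nabla^mw_\rho\|_{L^4(\mathbb R^3)}\le C\rho,\qquad \|\nabla^mw_\rho\|_{L^2(B_{2R})}\le C\rho R^{1/2},\\
|\nabla^m(w_\rho-w)|\le C/\rho\quad\text{on }B_{2r}.
\end{gathered}
\end{equation}
The first bound is clear. The second is the Stein-Tomas inequality $\|\widehat{g\,d\sigma}\|_{L^4(\mathbb R^3)}\le C\|g\|_{L^2(\mathbb S^2)}$ \cite[Chapter IX]{St}. The third is Plancherel's theorem in $(y_2,y_3)$. The last follows by Taylor expansion in $\eta$, whose remainder is $O(\rho^{-10}(1+|y|)^{10})$.

In each cube of a grid of side $6M^{-6}$ that lies in $\Omega$, choose three disjoint balls of radius $M^{-6}$ and label them $1,2,3$. Denote the centers by $x_j$ and the labels by $i(j)$. There are at most $CM^{18}$ centers, and every point of $\Omega$ is within $CM^{-6}$ of a center with any given label. Let $O_j$ be a permutation matrix with $O_j\mathbf e_{i(j)}=\mathbf e_2$. Fix a smooth radial $\theta\ge0$ that equals one on $B_1$ and is supported in $B_2$. Define
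\[
W(y)=\sum_j\big(\theta(\cdot/R)\,w_\rho\big)\big(O_j(y-\lambda x_j)\big).
\]
The summands have zero mean and disjoint compact supports in $\lambda\Omega$.

From now on we regard each function on $\Omega$ also as a function of $y\in\lambda\Omega$. We write $\tA=\lambda^{-2}A$ and $\tn=\lambda^{-1}\nabla$, and $|\cdot|_p$ is the norm of $L^p(\lambda\Omega,dy)$. The norms $Y,Z$ refer to $\sA=\tA$ on $L^2(\lambda\Omega)$. All other norms refer to the original variables. The projection $P$ and its $L^p$ norms are invariant under dilation. By scaling, for $0\le s\le2$,
\begin{equation}\label{sc}
\begin{gathered}
\|\psi\|_{L^\infty V^s}+\|\psi\|_{L^2V^{s+2}}\le C\lambda^{s-3/2}\|\psi\|_Z,\qquad \|\psi\|_{X(0,t_*)}\le\lambda^{1/2}\|\psi\|_Z,\\
\|\lambda^{-4}F\|_Y=\lambda^{-1/2}\|F\|_{L^2L^2}.
\end{gathered}
\end{equation}
Put $q=(\tA-1)W$. Each term of $q$ contains a derivative of $\theta(\cdot/R)$. Thus \eqref{wr} and Sobolev's inequality give, for $m\le4$,
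\begin{equation}\label{W}
\begin{gathered}
|\tn^mW|_\infty\le C,\qquad |\tn^mW|_4+|\tn^mW|_6\le M^C\rho,\qquad \|W\|_Z\le M^C\rho R^{1/2},\\
|\tn^mq|_2+|\tn^mq|_6\le M^C\rho R^{-1/2}.
\end{gathered}
\end{equation}

The operator $\sK\xi=\tn W\cdot P(\xi\tn W)$ is symmetric on $\dot L^2(\lambda\Omega)$, and $0\le\sK\le C$. Since $P(W\tn\psi)=-P(\psi\tn W)$ and $P(W\tn W)=0$,
\begin{equation}\label{QW}
\lambda^{-4}Q(W,W)\psi=\sK(\tA-1)\psi+\tn W\cdot P(q\tn\psi)+\tn\psi\cdot P(q\tn W).
\end{equation}
The model for the linearized operator is therefore
\[
L_0=\partial_\tau+\tA^2+a^2\sK(\tA-1).
\]

\begin{definition}
Let $0\le t'\le\lambda^{-4}$ and $I=[t',t_*]$. A function $\phi\in X(I)$ is \emph{admissible} if $\phi=\phi_*+aW+h$ on $I$, with $\|\phi_*\|_{X(I)}\le M$ and $\|h\|_Z\le R^{-1/4}$.
\end{definition}

An admissible function need not be a solution. It satisfies $\|\phi\|_{X(I)}\le\lambda^{3/5}$. Let $\mathcal E_\phi=\lambda^{-4}L_\phi-L_0$ for $t\in I$, and $\mathcal E_\phi=0$ for $t<t'$.

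\begin{lemma}\label{err}
Let $\phi$ be admissible and let $\omega$ be one of the weights $1,e^\tau,\varpi$. Then $\|\omega\mathcal E_\phi\psi\|_Y\le R^{-1/5}\|\omega\psi\|_Z$. On functions of zero mean, $L_0+\mathcal E_\phi$ has a right inverse $F\mapsto\psi$ with $\|\omega\psi\|_Z\le M^C\|\omega F\|_Y$.
\end{lemma}
\begin{proof}
The operator $\mathcal E_\phi$ contains no time derivative, so we may take $\omega=1$ in the first assertion. Set $[\phi]=\sup_\tau|\tn\phi|_6+(\int|\tA\phi|_6^2\,d\tau)^{1/2}$. By \eqref{B},
\begin{equation}\label{tri}
\|\lambda^{-4}B(\phi_1,\phi_2,\phi_3)\|_Y\le C[\phi_1][\phi_2][\phi_3].
\end{equation}
The inequalities $\|\nabla\psi\|_6\le C\|A\psi\|$ and $\|A\psi\|_6\le C\|\nabla A\psi\|$ are invariant under dilation. Together with $X\subset L^4V^3$ and \eqref{W}, they give
\begin{equation}\label{semi}
[\psi]\le C\|\psi\|_Z,\qquad [\phi_*]\le CM^{5/4}\lambda^{-1/2},\qquad [aW]+[MW]\le M^C\rho .
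\end{equation}
Hence $Q(\phi,\phi)-Q(aW,aW)=Q(\phi_*+h,\phi+aW)$ contributes at most $\rho^CR^{-1/4}\|\psi\|_Z$. The last two terms of \eqref{QW} contribute at most $\rho^CR^{-1/2}\|\psi\|_Z$. Finally, \eqref{G} and \eqref{sc} show that, whenever $\|\phi\|_X\le\lambda^{3/5}$,
\begin{equation}\label{Gs}
\|\lambda^{-4}G'(\phi)\psi\|_Y\le C\big(t_*^{1/2}\lambda^{6/5}+\lambda^{-1/4}\big)\|\psi\|_Z\le C\lambda^{-1/4}\|\psi\|_Z .
\end{equation}
The second assertion follows from Lemma \ref{RI} and a Neumann series.
\end{proof}

\subsection{Insertion of the packets}

We now add the packets to a given solution, at the price of an exponentially small change after time $t_*$. The correction $h$ is not required to vanish at $t=0$.

\begin{proposition}\label{ins}
Let $\phi_*$ be a strong solution on $[0,T]$ with $\|\phi_*\|_{X(0,T)}\le M^{1/9}$. There is a strong solution $\phi$ on $[0,T]$ such that
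\[
\phi=\phi_*+aW+h\ \text{ on }[0,t_*],\qquad \|h\|_Z\le R^{-1/4},\qquad \|\phi-\phi_*\|_{X(t_*,T)}\le e^{-M/2}.
\]
\end{proposition}
\begin{proof}
Let $\mathcal F(h)=\lambda^{-4}\big(\mathcal N(\phi_*+aW+h)-\mathcal N(\phi_*)\big)-L_0h$. It has zero mean if $h$ does, and $\mathcal F'(h)=\mathcal E_{\phi_*+aW+h}$. The residual $\mathcal F(0)$ is the sum of:
\begin{itemize}
\item $a(\tA+1)q+a^3\tn W\cdot P(q\tn W)$;
\item the terms $\lambda^{-4}B$ that contain both $\phi_*$ and $aW$;
\item $\lambda^{-4}(G(\phi_*+aW)-G(\phi_*))$.
\end{itemize}
Each has a factor $a$, and $e^\tau a=M$. So \eqref{W} and \eqref{tri}--\eqref{Gs} give $\|e^\tau\mathcal F(0)\|_Y\le\rho^CR^{-1/2}$.

Let $L_0^{-1}$ be the right inverse of Lemma \ref{RI} for the weight $e^\tau$. By Lemma \ref{err}, $h\mapsto-L_0^{-1}\mathcal F(h)$ is a contraction of the ball $\|e^\tau h\|_Z\le R^{-1/3}$ of functions with zero mean. Its fixed point gives a strong solution on $[0,t_*]$ with $\|\phi(t_*)-\phi_*(t_*)\|_{V^2}\le\lambda e^{-M}$. We continue it to $[t_*,T]$ by Lemma \ref{lin}(i) with $\Lambda=M^{1/9}$.
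\end{proof}

\subsection{Amplification}

The next lemma provides a linearized solution that is extremely small at time $t'$, yet visible to a given test function at time $t_*$.

\begin{lemma}\label{probe}
Let $\phi$ be admissible on $I=[t',t_*]$. Let $\zeta\in\dot V^{11/4}$ satisfy $\|\zeta\|_{V^{-2}}=1$ and $\|\zeta\|_{V^{11/4}}\le M$. Then $L_\phi\psi=0$ has a solution on $I$, of zero mean, with
\[
\|\psi(t')\|_{V^2}\le\lambda/\varpi(1),\qquad \|\psi\|_{L^2L^2}\le1,\qquad |(\psi(t_*),\zeta)|\ge\lambda^{-4}.
\]
\end{lemma}
\begin{proof}
We have $\|\nabla\zeta\|_\infty\ge c$ and $\|\nabla\zeta\|_{C^{1/4}}\le CM$. So some center satisfies $|\partial_{i(j)}\zeta(x_j)|\ge c$. After a translation and a permutation of the axes, $x_j=0$, $i(j)=2$ and $W=w_\rho$ on $B_{2r}$.

\emph{Step 1: construction of $\psi$.} Let $\theta_r=\theta(y/r)$ and $\psi_0=\theta_r\Psi$, where $\Psi$ is given by Lemma \ref{cell} and is independent of $y_3$. Then $\psi_0$ has zero mean. Write $(-\Delta-1)\Psi\nabla w=\Ub+\nabla\pi$ and $\Ub=\operatorname{curl}(\Xi\mathbf e_3)$. Here $\pi$ and $\Xi$ are periodic, with $H^1(\mathbb T)$ norms at most $C\|\Psi\|_{H^2(\mathbb T)}$.

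The derivatives of $\theta_r$ are $O(1/r)$, and so are $W-w$ and its gradient on $B_{2r}$. Therefore $(\tA-1)\psi_0\tn W$ differs from $\operatorname{curl}(\theta_r\Xi\mathbf e_3)+\tn(\theta_r\pi)$ by terms with a factor $O(1/r)$ supported in $B_{2r}$. The projection $P$ fixes the curl and annihilates the gradient. Thus
\begin{equation}\label{PU}
P\big((\tA-1)\psi_0\tn W\big)=\theta_r\Ub+\mathcal R,\qquad |\mathcal R|_p\le Cr^{3/p-1}\|\Psi\|_{H^2(\mathbb T)}\quad(p=\tfrac43,\,2).
\end{equation}
Also $|[\tA^2,\theta_r]\Psi|_2\le Cr^{1/2}\|\Psi\|_{H^3(\mathbb T)}$. By \eqref{cellq} and Lemma \ref{err},
\[
\|\varpi\psi_0\|_Z\le M^Cr^{3/2},\qquad \|\varpi(L_0+\mathcal E_\phi)\psi_0\|_Y\le M^Cr^{1/2}.
\]
The right inverse gives $\psi_1$ with $\|\varpi\psi_1\|_Z\le M^Cr^{1/2}$ such that $\psi=\psi_0+\psi_1$ solves $L_\phi\psi=0$ on $I$. The first two assertions follow from \eqref{sc}, which also gives
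\begin{equation}\label{ps}
\|\psi\|_{V^s}\le\rho^2\lambda^{s-3/2}\quad(0\le s\le2),\qquad \|\psi_1\|_{V^1}\le M^Cr^{1/2}\lambda^{-1/2}.
\end{equation}

\emph{Step 2: the negligible terms.} For $t\in I$ and $\xi\in V^{11/4}$,
\begin{equation}\label{id}
(\psi(t),\xi)=(\psi(t'),\xi)-\int_{t'}^t\big(A^2\psi+Q(\phi,\phi)\psi+G'(\phi)\psi,\xi\big).
\end{equation}
We estimate the integrand by \eqref{Qw}, \eqref{Gw}, $|(A^2\psi,\xi)|\le\|\psi\|_{V^{5/4}}\|\xi\|_{V^{11/4}}$ and \eqref{ps}. By \eqref{sc}, \eqref{W} and $V^{7/4}\subset W^{1,4}$,
\[
\|aW\|_{W^{1,4}}\le M^C\rho\lambda^{1/4},\qquad \|\phi-aW\|_{W^{1,4}}\le CR^{-1/4}\lambda^{1/4}.
\]
Moreover $|I|\le M\lambda^{-4}$ and $\int_I\|S\|\le CM^{1/2}\lambda^{-2}$. A first use of \eqref{id}, with $\|\psi\|_{V^{-1}}\le\|\psi\|$, gives $\|\psi\|_{V^{-11/4}}\le\rho^C\lambda^{-7/2}$. Interpolation with \eqref{ps} then gives $\|\psi\|_{V^{-1}}\le\lambda^{-11/5}$.

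Now take $t=t_*$ and $\xi=\zeta$ in \eqref{id}, and multiply by $\lambda^4$. The initial value, $A^2\psi$ and $G'(\phi)\psi$ contribute $O(\rho^C\lambda^{-1/5})$. The difference $(Q(\phi,\phi)-a^2Q(W,W))\psi$ contributes $O(\rho^CR^{-1/4})$. The term $a^2Q(W,W)\psi_1$ contributes $O(M^C\rho^2r^{1/2})$. Hence
\begin{equation}\label{red}
\lambda^4(\psi(t_*),\zeta)=-\int_{\lambda^4t'}^Ma^2\,(Q(W,W)\psi_0,\zeta)\,d\tau+O(M^C\rho^2r^{1/2}).
\end{equation}

\emph{Step 3: the dipole.} By \eqref{QW}, \eqref{PU} and integration by parts,
\[
-(Q(W,W)\psi_0,\zeta)=\int_{\lambda\Omega}\Big(\theta_rW\Ub+W\mathcal R+WP(q\tn\psi_0)+\psi_0P(q\tn W)\Big)\cdot(\nabla\zeta)(y/\lambda)\,dy .
\]
The term with $\mathcal R$ is at most $CM|W|_4|\mathcal R|_{4/3}\le M^C\rho r^{5/4}$. The two terms with $q$ are $O(\rho^CR^{-1/2})$, by H\"older's inequality with exponents $4,2,4$ and Sobolev's inequality. In the first term we replace $W$ by $w$, then $\nabla\zeta$ by $\nabla\zeta(0)$, and then the periodic function $w\Ub$ by its mean. Each replacement costs at most $M^Cr^2$. By \eqref{dip}, what remains is $c_0r^3\delta(\tau)\partial_2\zeta(0)$, where $c_0=|\mathbb T|^{-1}\int\theta$. Since $\lambda^4t'\le1$, \eqref{red} and \eqref{dip} yield
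\[
\lambda^4|(\psi(t_*),\zeta)|\ge cM^{-1}r^3-M^C\big(\rho^2r^{1/2}+\rho r^{5/4}+r^2\big)\ge cM^{-1}\rho^{2.7}-M^C\rho^{2.45}\ge1.\qedhere
\]
\end{proof}

By duality, solutions of the adjoint equation are amplified. They also remain smooth enough for the argument to be repeated.

\begin{proposition}\label{amp}
Let $\phi$ be admissible on $I=[t',t_*]$, and let $L_\phi^*z=g$ on $I$ with $z(t_*)\neq0$. Suppose that
\[
\|z(t_*)\|_{V^{11/4}}\le M\|z(t_*)\|_{V^{-2}},\qquad \|g\|_{L^2(I;V^1)}\le\lambda^{-10}\|z(t_*)\|_{V^{-2}}.
\]
Then
\[
\|z(t')\|_{V^{-2}}\ge\exp\big(\tfrac12\ell^{3/2}\big)\|z(t_*)\|_{V^{-2}},\qquad \|z(t')\|_{V^{11/4}}\le\lambda^{100}\|z(t')\|_{V^{-2}}.
\]
\end{proposition}
\begin{proof}
Normalize $\|z(t_*)\|_{V^{-2}}=1$. Lemma \ref{probe} with $\zeta=z(t_*)$ and \eqref{dual} give
\[
\lambda^{-4}\le\lambda\,\varpi(1)^{-1}\|z(t')\|_{V^{-2}}+\lambda^{-10}.
\]
This proves the first estimate, because $\log\varpi(1)=\ell^{3/2}-\ell^{1/2}$.

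Next, Lemma \ref{err} with $\omega=1$ and \eqref{sc} provide $\psi$ with $L_\phi\psi=z$ on $I$ and $\|\psi\|_{X(I)}\le M^C\|z\|_{L^2L^2}$. Inserting it into \eqref{dual}, we get
\[
\|z\|_{L^2L^2}\le M^C(1+\|z(t')\|_{V^{-2}})\le 2M^C\|z(t')\|_{V^{-2}}.
\]
The second estimate now follows from \eqref{bw} with $\Lambda=\lambda$.
\end{proof}

\section{Non-uniqueness}

\subsection{The initial datum}

Let $\Phi_0$ be as in Theorem \ref{T2}. Choose $M_1$ large and define $M_{k+1}=\lambda_k^{100}$. Here and below, an index $k$ marks the objects of Section 4 for $M=M_k$. Put $t_k=M_k\lambda_k^{-4}$ and $I_k=[t_{k+1},t_k]$. Since $\log\lambda_{k+1}=(100\,\ell_k^{1.03})^{1.03}$, we have
\begin{equation}\label{gap}
t_{k+1}\le\lambda_k^{-4},\qquad \exp\big(\tfrac12\ell_k^{3/2}\big)\ge\lambda_{k+1}^{80}.
\end{equation}

Let $\Phi_k$ be the solution given by Proposition \ref{ins} for $\phi_*=\Phi_{k-1}$ and $M=M_k$. The induction can continue, because $\|\Phi_k\|_{X(0,T)}\le\lambda_k\le M_{k+1}^{1/9}$. By \eqref{sc} and \eqref{W}, for $0\le s<3/2$,
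\[
\|\Phi_k-\Phi_{k-1}\|_{C([0,T];V^s)\cap L^2(0,T;V^{s+2})}\le C\big(\lambda_k^{s-3/2}R_k+e^{-M_k/2}\big).
\]
The sum over $k$ is finite for every such $s$, and it tends to zero as $M_1\to\infty$. So $\Phi_k$ converges in all these spaces to a limit $\Phi$. We set $\phi_0=\Phi(0)$, and then $\|\phi_0-\Phi_0(0)\|_{H^{s_0}}<\varepsilon$ for large $M_1$.

Furthermore,
\begin{equation}\label{tail}
\|\Phi-\Phi_k\|_{X(t_{k+1},T)}\le\sum_{j>k}e^{-M_j/2}\le1\qquad(k\ge0).
\end{equation}
Thus $\Phi$ is a strong solution on $[t,T]$ for every $t>0$. Moreover, every $\phi$ with $\|\phi-\Phi\|_{X(I_k)}\le1$ is admissible on $I_k$ for $M=M_k$, with $\phi_*=\Phi_{k-1}+(\phi-\Phi_k)$.

\subsection{The linearized problem}

Fix $\zeta_1\in\dot V^{11/4}$ with $\|\zeta_1\|_{V^{-2}}=1$. We may assume that $\|\zeta_1\|_{V^{11/4}}\le M_1$. For $n\ge2$, let
\[
\|\psi\|_{(n)}=\max_{1\le k<n}\lambda_k\|\psi\|_{X(I_k)}.
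\]

\begin{lemma}\label{ctrl}
There is a constant $C_1$, independent of $n$, with the following property. If $\phi\in X(t_n,t_1)$ and $\|\phi-\Phi\|_{(n)}\le1$, then $L_\phi\psi=0$ has a solution on $[t_n,t_1]$ with $(\psi(t_1),\zeta_1)=1$ and $\|\psi\|_{(n)}\le C_1$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the Hilbert space of solutions of $L_\phi\psi=0$ with zero mean, normed by
\[
\|\psi\|_{\mathcal H}^2=\lambda_n^{140}\|\psi(t_n)\|_{V^2}^2+\sum_{k<n}\lambda_k^{140}\|\psi\|_{L^2(I_k;V^{-1})}^2 .
\]
By \eqref{fw} with $\Lambda=\lambda_k$,
\[
\|\psi\|_{X(I_k)}\le C\|\psi(t_{k+1})\|_{V^2}+C\lambda_k^{-10}\|\psi\|_{\mathcal H}.
\]
Downward induction on $k$ gives $\|\psi\|_{X(I_k)}\le\lambda_k^{-1}\|\psi\|_{\mathcal H}$, that is, $\|\psi\|_{(n)}\le\|\psi\|_{\mathcal H}$. It therefore suffices to show that the functional $\psi\mapsto(\psi(t_1),\zeta_1)$ has norm $\kappa\ge\kappa_0:=\lambda_1^{-80}$ on $\mathcal H$. We can then take $C_1=1/\kappa_0$.

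Suppose that $\kappa<\kappa_0$. By the Riesz theorem there are $\zeta_n$ and $g$ of zero mean such that
\[
(\psi(t_1),\zeta_1)=(\psi(t_n),\zeta_n)-\int_{t_n}^{t_1}(\psi,g)\qquad\text{for all }\psi\in\mathcal H,
\]
with $\|\zeta_n\|_{V^{-2}}\le\lambda_n^{70}\kappa$ and $\|g\|_{L^2(I_k;V^1)}\le\lambda_k^{70}\kappa$. Let $z$ solve $L_\phi^*z=g$ with $z(t_1)=\zeta_1$. As $\psi(t_n)\in\dot V^2$ is arbitrary, \eqref{dual} shows that $z(t_n)=\zeta_n$. We claim that, for $1\le k\le n$,
\[
\|z(t_k)\|_{V^{-2}}\ge\lambda_k^{80}\kappa_0,\qquad \|z(t_k)\|_{V^{11/4}}\le M_k\|z(t_k)\|_{V^{-2}}.
\]
This holds for $k=1$. If it holds for some $k<n$, then $\|g\|_{L^2(I_k;V^1)}\le\lambda_k^{-10}\|z(t_k)\|_{V^{-2}}$. Proposition \ref{amp} applies on $I_k$, and with \eqref{gap} it gives the claim for $k+1$. For $k=n$, the claim contradicts the bound on $\zeta_n$.
\end{proof}

\subsection{Proof of Theorem \ref{T2} and Corollary \ref{C}}

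Let $\vartheta_0=1/(2C_1)$, fix $\vartheta\in[0,\vartheta_0]$, and put $J(\phi)=(\phi(t_1)-\Phi(t_1),\zeta_1)$. For $n\ge2$, let $\Sigma_n$ be the set of strong solutions on $[t_n,t_1]$ such that
\[
\|\phi-\Phi\|_{(n)}\le2C_1J(\phi),\qquad J(\phi)\le\vartheta .
\]
This set contains $\Phi$ and is bounded in $X(t_n,t_1)$. It is weakly closed, since the Aubin-Lions lemma allows us to pass to the limit in \eqref{N}. So $J$ attains its maximum on $\Sigma_n$ at some $\phi_n$, and $\|\phi_n-\Phi\|_{(n)}\le1$.

We claim that $J(\phi_n)=\vartheta$. Otherwise, let $\psi$ be given by Lemma \ref{ctrl} for $\phi=\phi_n$. By Lemma \ref{lin}(i), the solution $\phi_\epsilon$ with value $\phi_n(t_n)+\epsilon\psi(t_n)$ at $t_n$ equals $\phi_n+\epsilon\psi+o(\epsilon)$ in $X(t_n,t_1)$. Hence $J(\phi_\epsilon)=J(\phi_n)+\epsilon+o(\epsilon)$ and, for small $\epsilon>0$,
\[
\|\phi_\epsilon-\Phi\|_{(n)}\le2C_1J(\phi_n)+C_1\epsilon+o(\epsilon)\le2C_1J(\phi_\epsilon).
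\]
So $\phi_\epsilon\in\Sigma_n$, which contradicts maximality.

Now let $n\to\infty$. A diagonal subsequence converges weakly in each $X(t_k,t_1)$ to a solution $\phi^\vartheta$ on $(0,t_1]$ with
\[
J(\phi^\vartheta)=\vartheta,\qquad \|\phi^\vartheta-\Phi\|_{X(I_k)}\le\lambda_k^{-1}\quad(k\ge1).
\]
Thus $\phi^\vartheta-\Phi\in X(0,t_1)$, and this difference tends to zero in $V^2$ as $t\to0$. By \eqref{tail}, $\|\phi^\vartheta(t_1)-\Phi_0(t_1)\|_{V^2}$ is as small as we wish when $M_1$ is large. So Lemma \ref{lin}(i) continues $\phi^\vartheta$ as a strong solution up to $T$. Consequently $\phi^\vartheta\in C([0,T];V^s)\cap L^2V^{s+2}$ for all $s<3/2$, and $\phi^\vartheta(0)=\phi_0$.

Taking $s=5/4$, we find $\phi^\vartheta\in L^{16/5}V^{5/2}\cap L^{16/3}V^2$. Hence $\mu\nabla\phi^\vartheta$, $\ub$ and $\nabla p$ belong to $L^2L^2$, and the equation gives $\phi^\vartheta_t\in L^{8/5}V^{-1}$. So $\phi^\vartheta$ is a weak solution. The energy identity holds between any two positive times. It extends to $t=0$ by continuity in $H^1$, which proves (i).

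If two of these solutions agree at a time in $(0,t_1]$, they agree at $t_1$, because strong solutions are unique. Their values of $J$ then coincide. This proves (ii).

For Corollary \ref{C}, the positive assertions follow from Theorem \ref{T1} and $H^{3/2}\subset W^{1,3}$. For the others, recall that $V^2$ is dense in $H^s$ when $s<3/2$. If $q<3$, then $H^s$ is densely embedded in $W^{1,q}$ for $s$ close to $3/2$. It remains to apply Theorem \ref{T2} to the local strong solution from each datum in $V^2$.\qed

\section{Appendix}

Let $\sA\ge0$ be a self-adjoint operator on a real Hilbert space, and let $\sV^s$ be the scale of spaces defined by $(1+\sA)^{s/2}$. Let $\sK$ be symmetric with $0\le\sK\le C$. With $a$, $\varpi$, $Y$ and $Z$ as in Section 4, put
\[
\sD=\sA-1,\qquad L_0=\partial_\tau+\sA^2+a^2\sK\sD .
\]
On an interval of length at most $M+1$ with left endpoint $\tau_0$, the spectral theorem gives
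\begin{equation}\label{MR}
\|\psi\|_Z\le M^C\big(\|\psi(\tau_0)\|_{\sV^2}+\|\psi_\tau+\sA^2\psi\|_Y\big).
\end{equation}
On $(\ell,M)$ we have $a\le1$ and $\int a^2\le1/2$, and
\[
\frac{d}{d\tau}\|\psi\|^2+\|\sA\psi\|^2\le Ca^2\|\psi\|^2+2\|L_0\psi\|\|\psi\|.
\]
By Gronwall's inequality and \eqref{MR}, the initial value problem on $(\ell,M)$ is solvable, with
\begin{equation}\label{late}
\|\psi\|_Z\le M^C\big(\|\psi(\ell)\|_{\sV^2}+\|L_0\psi\|_Y\big).
\end{equation}
On $(0,\ell)$, the initial value problem can amplify by a factor exponential in $M^2$. If the initial value is left free, however, the loss is only polynomial.

\begin{lemma}\label{RI}
Let $\omega$ be one of the weights $1,e^\tau,\varpi$. There is a linear map $F\mapsto\psi$ such that $L_0\psi=F$ on $(0,M)$ and $\|\omega\psi\|_Z\le M^C\|\omega F\|_Y$.
\end{lemma}
\begin{proof}
It suffices to treat $\omega=e^{-\sigma\tau}$ with $-1\le\sigma\le\sqrt\ell$, on an interval $(0,\tau_1)$ with $\tau_1\le M$. Indeed, for $\varpi$ we take $\sigma=\sqrt\ell$ and $\tau_1=\ell$, and we continue by \eqref{late}. Set
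\[
\kappa=\sigma+1\ge0,\qquad \sM=1+\sA+a^2\sK .
\]
The equation for $\varphi=\omega\psi$ is $\varphi_\tau+\kappa\varphi+\sM\sD\varphi=\omega F$. We extend $F$ by zero to $(-1,\tau_1)$.

\emph{Step 1: an estimate for the adjoint.} We claim that every $v\in C^1_c((-1,\tau_1);\sV^4)$ satisfies
\begin{equation}\label{car}
\|v\|_Y\le M^C\|g\|_{L^2\sV^{-2}},\qquad g=-v_\tau+\kappa v+\sD\sM v .
\end{equation}
Reverse time, and denote the new time derivative by a prime and the new final time by $t_f$. Then $\sM$ is nondecreasing and $1+\sA\le\sM\le CM^2(1+\sA)$. Let $\xi$ and $\eta$ solve
\[
\xi'+\kappa\xi+\sD^2\xi=g,\qquad \eta'+\kappa\eta=\sD\xi-\sM v,
\]
with zero initial values. Testing the first equation with $\xi$ gives
\[
\sup\|\xi\|+\|\xi\|_{L^2\sV^2}\le M^C\|g\|_{L^2\sV^{-2}}.
\]
The functions $\sD\eta$ and $v-\xi$ solve the same ordinary differential equation in $\sV^{-2}$ and vanish initially. So $\sD\eta=v-\xi$, and in particular $\eta\in L^2\sV^4\cap H^1\sV^0$. It follows that
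\[
\sM^{-1}(\eta'+\kappa\eta)+\sD\eta=\sM^{-1}\sD\xi-\xi .
\]
The right side has $\sV^1$ norm at most $2\|\xi\|_{\sV^1}$. We multiply by $\eta'$ and integrate. Since $\sM^{-1}$ is nonincreasing, $2(\sM^{-1}\eta,\eta')\ge(\sM^{-1}\eta,\eta)'$, so the term with $\kappa$ has a nonnegative integral. Also $\sD\eta=-\xi$ at $t_f$. Therefore
\[
cM^{-2}\|\eta'\|_{L^2\sV^{-1}}^2\le2\|\xi\|_{L^2\sV^1}\|\eta'\|_{L^2\sV^{-1}}+\tfrac12\|\xi(t_f)\|\|\eta(t_f)\|.
\]
Because $(1+\sA)\eta=\sD\eta+2\eta$,
\[
\|\eta(t_f)\|\le\|\xi(t_f)\|+2\|\eta(t_f)\|_{\sV^{-1}}\le\|\xi(t_f)\|+CM^{1/2}\|\eta'\|_{L^2\sV^{-1}}.
\]
Hence $\eta'$ and $\eta$ are bounded in $L^2\sV^{-1}$ by $M^C\|g\|_{L^2\sV^{-2}}$. As $v=\sM^{-1}(\sD\xi-\eta'-\kappa\eta)$, this proves \eqref{car}.

\emph{Step 2: duality.} By \eqref{car}, the functional $g\mapsto\int(\omega F,v)\,d\tau$ is well defined and bounded on a subspace of $L^2\sV^{-2}$. The Riesz theorem on the closure of this subspace gives $\varphi\in L^2\sV^2$. It depends linearly on $F$, has norm at most $M^C\|\omega F\|_Y$, and satisfies
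\[
\varphi_\tau+\sA^2\varphi=\omega F-\sigma\varphi-a^2\sK\sD\varphi\quad\text{on }(-1,\tau_1).
\]
The right side is bounded in $Y$ by $M^C\|\omega F\|_Y$. Multiply $\varphi$ by a cut-off function that vanishes near $\tau=-1$ and equals one for $\tau\ge0$. Then \eqref{MR} completes the proof.
\end{proof}

\end{document}
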